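\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\mathop{\mathrm{Im}}\nolimits}
\newcommand{\re}{\mathop{\mathrm{Re}}\nolimits}
\newcommand{\dist}{\mathop{\mathrm{dist}}\nolimits}
\newcommand{\diag}{\mathop{\mathrm{diag}}\nolimits}

\title{Poisson statistics of eigenvalues in the pure point regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the Anderson model on $\Z^d$, we show that pure point spectrum alone forces the eigenvalues and their
localization centers to have Poisson statistics at almost every energy. No decay estimate is assumed.
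The same argument gives Poisson statistics on random regular graphs at almost every energy where the Green
function of the limiting tree has a summable fractional moment, which is the sharp localization criterion of
Aizenman and Warzel.
\end{abstract}

\section{Result}

A basic expectation in the theory of disordered systems is that the spectral type of a random operator
determines the fine structure of its eigenvalues. Pure point spectrum should come with Poisson statistics, and
absolutely continuous spectrum with random matrix statistics. This is known as the spectral statistics
conjecture (see \cite{AW06,DE,Ge}). Poisson statistics has been established for many models, starting with
\cite{Mo,Mi}, but the proofs need much more than pure point spectrum. They cut the system into independent pieces,
so the eigenfunctions must decay fast enough for the cut to move an eigenvalue by less than the mean level
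spacing. Pure point spectrum provides no such rate. On a random regular graph the required rate is not available
near the mobility edge either, because the volume grows exponentially. Here we derive the Poisson law without
making the cut.

Let $A$ be a bounded, real symmetric, translation invariant operator on $\ell^2(\Z^d)$, for example the adjacency
operator. Let $H=A+V$, where $V$ is multiplication by independent random variables $\omega_x$ with a common bounded
density $\rho$. Denote by $\mu_x$ the spectral measure of $\delta_x$. The measure $\E\mu_0$ has a bounded density
$\nu$, the density of states. Almost surely all eigenvalues $E_j$ of $H$ are simple (Lemma \ref{lem:simple}).
Let $\psi_j$ be the normalized eigenfunctions, and let $x_j$ be the lexicographically first point where $|\psi_j|$
is maximal. Consider the point process
\[
\Xi_{E,L}=\sum_j \delta_{(L^d(E_j-E),\;x_j/L)}
\]
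on $\R\times\R^d$. Convergence of random measures always means convergence in distribution for the vague topology.

\begin{theorem}\label{thm1}
Suppose that the spectrum of $H$ in an open interval $I$ is almost surely pure point. Then for Lebesgue a.e.\
$E\in I$, the process $\Xi_{E,L}$ converges as $L\to\infty$ to the Poisson process with intensity
$\nu(E)\,dt\,dp$.
\end{theorem}

The recent preprint \cite{O} states that the nearest neighbor Anderson model on $\Z^2$ with uniformly distributed
potential almost surely has pure point spectrum, at every positive disorder. This is exactly the input of Theorem
\ref{thm1}. The following corollary is the only place where we use it.

\begin{corollary}
Given the theorem of \cite{O}, for that model $\Xi_{E,L}$ converges to the Poisson process with intensity
$\nu(E)\,dt\,dp$ at every positive disorder and for a.e.\ $E\in\R$.
\end{corollary}

Our second result concerns finite systems. Fix $K\ge2$. Let $H_N=A_N+V$, where $A_N$ is the adjacency matrix of a
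uniformly random simple $(K+1)$-regular graph on $N$ vertices, independent of $V$, and $(K+1)N$ is even.
Let $\nu_K$ be the density of states of the Anderson model on the infinite $(K+1)$-regular tree. Let $\T$ be the
rooted tree in which every vertex has $K$ children, and $G^\T$ the Green function of the Anderson model on $\T$.
Define
\[
\mathcal L=\Big\{E:\ \sum_{y\in\T}\E|G^\T(0,y;E+i0)|^s<\infty\ \text{ for some } s\in(0,1)\Big\}.
\]

\begin{theorem}\label{thm2}
Let $\rho$ be bounded, compactly supported and continuous almost everywhere. Then for Lebesgue a.e.\
$E\in\mathcal L$, the process $\sum_j\delta_{N(E_j-E)}$, formed from the eigenvalues of $H_N$, converges as
$N\to\infty$ to the Poisson process with intensity $\nu_K(E)\,dt$.
\end{theorem}

\begin{remark}
The joint statistics of eigenvalues and eigenfunction locations of the infinite volume operator was introduced by
Killip and Nakano \cite{KN}, who proved the Poisson limit assuming exponential decay of fractional moments.
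Later results on Poisson statistics, such as \cite{GK,DE,FZ,Ha}, also rest on quantitative localization. To our
knowledge, the implication from the spectral type alone was open.
\end{remark}

\begin{remark}
Poisson statistics in the localized phase of random regular graphs is the problem discussed in \cite{AW06,Ge}.
Geisinger \cite{Ge} proved it for large disorder. The phase diagram for Gaussian disorder and large degree is
studied in \cite{LL}. To see how far Theorem \ref{thm2} reaches, let
\[
\varphi(E)=\lim_{s\uparrow1}\lim_{|y|\to\infty}|y|^{-1}\log\E|G^\T(0,y;E+i0)|^s .
\]
If $\varphi(E)<-\log K$, then $E\in\mathcal L$. Aizenman and Warzel \cite{AW13} showed, under a regularity
assumption on $\rho$ which the uniform density satisfies, that the tree has absolutely continuous spectrum at a.e.\
energy with $\varphi(E)>-\log K$. So Theorem \ref{thm2} covers the localized phase, except possibly for the critical
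set $\varphi(E)=-\log K$.
\end{remark}

\begin{remark}
Theorem \ref{thm1} is about the eigenvalues of $H$ itself. We do not prove that pure point spectrum implies Poisson
statistics for the restrictions of $H$ to boxes in $\Z^d$. Nor do we address the random matrix half of the
conjecture.
\end{remark}

\section{Preliminaries}\label{sec:pre}

In this section $X$ is a countable set, $A$ is a bounded real symmetric operator on $\ell^2(X)$, and $H=A+V$ with
$V$ as above. We write $G(z)=(H-z)^{-1}$, with matrix elements $G(x,y;z)$. For $B\subset X$, let $H^{(B)}$ be the
restriction of $H$ to $X\setminus B$, and let $G^{(B)}$ be its resolvent, extended by zero. The dot denotes the
bilinear product $u\cdot v=\sum_y u(y)v(y)$.

For nonreal $z$ put
\[
u_x(z)=\delta_x-G^{(x)}(z)A\delta_x,\qquad S_x(z)=z-A_{xx}+A\delta_x\cdot G^{(x)}(z)A\delta_x .
\]
Neither depends on $\omega_x$. The Schur complement formula reads
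\begin{equation}\label{schur}
G(y,y';z)=G^{(x)}(y,y';z)+\frac{u_x(y;z)\,u_x(y';z)}{\omega_x-S_x(z)} .
\end{equation}
In particular, $G(x,x;z)=(\omega_x-S_x(z))^{-1}$ and $G(z)\delta_x=G(x,x;z)u_x(z)$. The resolvent identity gives
\begin{gather}
S_x(z)-S_x(z')=(z-z')\,u_x(z)\cdot u_x(z'),\label{diff}\\
\im S_x(z)=\im z\,\|u_x(z)\|^2,\qquad \im G(x,x;z)=\im z\,\|G(z)\delta_x\|^2 .\label{ward}
\end{gather}
By the spectral theorem, $\|u_x(E+i\eta)\|$ is at least $1$ and is nonincreasing in $\eta>0$.

For $\im w>0$, let $P_w(t)=\pi^{-1}\im(t-w)^{-1}$ and $P\rho(w)=\int P_w\rho\,dt$. Let $\bar\mu_x$ be the average
of $\mu_x$ over $\omega_x$ alone. Its Poisson integral is
\begin{equation}\label{avg}
\frac1\pi\int\im G(x,x;z)\,\rho(\omega_x)\,d\omega_x=P\rho(S_x(z))\le\|\rho\|_\infty .
\end{equation}
Hence $\bar\mu_x$ has a density bounded by $\|\rho\|_\infty$. This is the usual spectral averaging \cite{SW}.
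It has the following well known consequence (cf.\ \cite{Si}).

\begin{lemma}\label{lem:simple}
Almost surely all eigenvalues of $H$ are simple.
\end{lemma}

\begin{proof}
If $E$ is a multiple eigenvalue, choose $x$ with $\mu_x(\{E\})>0$. Some eigenvector for $E$ vanishes at $x$, so
$E$ is an eigenvalue of $H^{(x)}$. The eigenvalues of $H^{(x)}$ form a countable set which does not depend on
$\omega_x$. This set is $\bar\mu_x$-null, hence almost surely $\mu_x$-null.
\end{proof}

The rest of this section is needed only for Theorem \ref{thm2}. For $s\in(0,1)$ there is $C_s\ge1$, depending only
on $s$ and $\rho$, such that $\int|\lambda-a|^{-s}\rho(\lambda)d\lambda\le C_s$ for all complex $a$, and
\begin{equation}\label{fm}
\E\big(|G(x,y;z)|^s\ \big|\ \omega_v,\ v\ne x,y\big)\le C_s .
\end{equation}
This is the a priori bound of the fractional moment method (\cite{AM}, \cite[Chapter 8]{AW15}). By \eqref{ward},
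\begin{equation}\label{crude}
\E\big(\|G(z)\delta_x\|^s\ \big|\ \omega_v,\ v\ne x\big)\le C_s|\im z|^{-s/2}.
\end{equation}

For finite $X$ and a set $\gamma=\{\gamma_0,\dots,\gamma_k\}$, listed in any order, Cramer's rule gives
\[
W_\gamma:=\frac{\det(H^{(\gamma)}-z)}{\det(H-z)}
=\prod_{j=0}^kG^{(\gamma_0,\dots,\gamma_{j-1})}(\gamma_j,\gamma_j;z).
\]
Integrating over $\omega_{\gamma_0},\omega_{\gamma_1},\dots$ in this order, we get
\begin{equation}\label{W}
\E\big(|W_\gamma|^s\ \big|\ \omega_v,\ v\notin\gamma\big)\le C_s^{k+1}.
\end{equation}
If $A$ is the adjacency matrix of a tree and $\gamma$ is the path from $x$ to $y$, then $|W_\gamma|=|G(x,y;z)|$.

Finally, let $J_R$ be the Anderson Hamiltonian on a path with $R$ vertices. For a complex $R\times R$ matrix $Q$ set
\[
\Psi(Q)=\E|\det(J_R-Q)|^{-s}.
\]
The proof of \eqref{W} shows that $\Psi\le C_s^R$. The same bound for a larger exponent gives uniform
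integrability. Since the determinant is almost surely nonzero, it follows that $\Psi$ is continuous.

\section{Proof of Theorem \ref{thm1}}

\subsection{Idea of the proof}

We adapt the argument of Dolgopyat and N\'andori \cite{DN} on encounters of two billiard particles. They obtain the
exponential law from its infinitesimal form: the chance of one more event does not depend on the events already
seen. To exclude a second coincidence near a given one, they freeze the trajectories and tune one real parameter,
the speed. A coincidence occupies only a short interval of this parameter, and the price is a null set of exceptional
parameter values.

We freeze the potential at all sites but one, and tune $\omega_x$. Put $N=L^d$. At a typical energy $E$ in the pure
point spectrum, $S_x$ has a finite derivative. So the values of $\omega_x$ which produce an eigenvalue near $x$,
within $O(1/N)$ of $E$, form an interval of length $O(1/N)$ around $S_x(E)$. By \eqref{schur}, moving $\omega_x$
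into this interval adds one point to the rescaled process and leaves the others in place. The rate at which points are
added is the spatial average of $\rho(S_x(E))$, which is deterministic by the ergodic theorem. These two facts give
a differential equation for the Laplace functional, and its solution is the Poisson one.

\begin{remark}
The characterization of the Poisson process by the insertion of a point goes back to Mecke \cite{Me}. The link
between pure point spectrum and the derivative of $S_x$ is due to Simon and Wolff \cite{SW}. Poisson kernels were
used as test functions by Minami \cite{Mi}.
\end{remark}

\subsection{Microscopic scale}

We work in a setting which covers both theorems. For each value of a parameter $N\to\infty$ we are given a set $X$
and an operator $A$ as in Section \ref{sec:pre}. The operator $A$ may be random, independent of $V$. We are also
given a map $p:X\to\R^d$ such that $N^{-1}\sum_x\delta_{p(x)}$ converges vaguely to a Radon measure $m$.
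Fix $E$, put $z_w=E+w/N$, and define a random measure on $\R\times\R^d$ by
\[
\xi_N(F)=\sum_x\int F\big(N(t-E),p(x)\big)\,d\mu_x(t).
\]
For random variables $Z_x$, we write $Z_x=o(1)$ if
\[
N^{-1}\sum_{|p(x)|\le T}\Prob(|Z_x|>\eps)\to0\qquad\text{for all }\eps,T>0 .
\]

\begin{proposition}\label{prop:crit}
Suppose that there are a constant $\nu\ge0$ and random variables $r_x\in[0,\|\rho\|_\infty]$, $\sigma_x\in\R$,
$D_x>0$, not depending on $\omega_x$, such that the following hold whenever $\im w>0$, $g\in C_c(\R^d)$ and
$\eps,T>0$.
\begin{itemize}
\item[(a)] $P\rho(S_x(z_w))-r_x=o(1)$.
\item[(b)] After multiplication by $1_{\{r_x>\eps\}}$, each of the following is $o(1)$:
\begin{gather*}
\frac{D_x}N,\qquad \frac{N(S_x(z_w)-\sigma_x)}{D_x}-w,\qquad
\frac1{D_x}\sum_yg(p(y))\,u_x(y;z_w)^2-g(p(x)),\\
\int_{-T}^T|\rho(\sigma_x+tD_x/N)-r_x|\,dt .
\end{gather*}
\item[(c)] $N^{-1}\sum_xg(p(x))\,r_x\to\nu\int g\,dm$ in $L^1$.
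\end{itemize}
Then $\xi_N$ converges to the Poisson process with intensity $\nu\,dt\,dm$.
\end{proposition}

\begin{proof}
{\bf Step 1: test functions.}
Consider finite sums $F(t,p)=\sum_kg_k(p)P_{w_k}(t)$ with $0\le g_k\in C_c(\R^d)$. For such $F$,
\[
Y:=\xi_N(F)=\frac1{\pi N}\sum_k\sum_xg_k(p(x))\im G(x,x;z_{w_k}).
\]
By \eqref{avg}, (a) and (c), we have $\E Y\to\nu\iint F\,dt\,dm$.

Let $0\le F_0\in C_c(\R\times\R^d)$. Convolving $F_0$ in $t$ with a narrow Poisson kernel and taking Riemann sums,
we find $F$ as above with $|F-F_0|\le\delta g_0(p)P_i(t)$. Here $\delta$ is arbitrarily small and $g_0\in C_c(\R^d)$
depends only on $F_0$. Since $\E\xi_N(g_0P_i)$ is bounded, convergence of the Laplace functionals will follow from
\begin{equation}\label{laplace}
\E e^{-Y}\to\exp\Big(-\nu\iint(1-e^{-F})\,dt\,dm\Big).
\end{equation}

{\bf Step 2: tuning one site.}
Fix $x$. Let $Y(\lambda)$ be the value of $Y$ when $\omega_x=\lambda$, and let $Y^{(x)}$ be the same sum computed
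from $G^{(x)}$. By \eqref{schur},
\[
Y(\lambda)=Y^{(x)}+\frac1{\pi N}\sum_k\im\frac{\sum_yg_k(p(y))\,u_x(y;z_{w_k})^2}{\lambda-S_x(z_{w_k})}.
\]
Substitute $\lambda=\sigma_x+tD_x/N$. On $\{r_x>\eps\}$, condition (b) gives
$\lambda-S_x(z_{w_k})=(t-w_k+o(1))D_x/N$. Therefore, uniformly in $t\in\R$,
\begin{gather}
Y(\lambda)=Y^{(x)}+F(t,p(x))+o(1),\label{tune}\\
\pi^{-1}\im(\lambda-S_x(z_{w_k}))^{-1}\,d\lambda=(P_{w_k}(t)+o(1))\,dt .\label{jac}
\end{gather}
The actual value of $\omega_x$ corresponds to $|t|\le T$ with conditional probability at most
$2T\|\rho\|_\infty D_x/N$. Since $F\to0$ as $|t|\to\infty$, \eqref{tune} also yields
\begin{equation}\label{untuned}
Y=Y^{(x)}+o(1)\qquad\text{on }\{r_x>\eps\}.
\end{equation}

{\bf Step 3: the differential equation.}
For $\tau\in[0,1]$ let $\Phi_N(\tau)=\E e^{-\tau Y}$. Then
$-\Phi_N'(\tau)=\E(Ye^{-\tau Y})=N^{-1}\sum_x\E I_x(\tau)$, where
\[
I_x(\tau)=\sum_k\frac{g_k(p(x))}\pi\int\im\frac1{\lambda-S_x(z_{w_k})}\;e^{-\tau Y(\lambda)}\rho(\lambda)\,d\lambda .
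\]
These variables are uniformly bounded, and by (a),
\[
0\le I_x(\tau)\le I_x(0)=r_x\int F(t,p(x))\,dt+o(1).
\]
So on $\{r_x\le\eps\}$ we have $I_x(\tau)=O(\eps)+o(1)$. On $\{r_x>\eps\}$, by \eqref{tune}, \eqref{jac} and the last
part of (b), the range $|t|\le T$ contributes
\[
r_x\,e^{-\tau Y^{(x)}}\int_{-T}^TF(t,p(x))\,e^{-\tau F(t,p(x))}\,dt+o(1).
\]
The range $|t|>T$ contributes at most as much as it does for $\tau=0$. By subtraction, that amount is
$r_x\int_{|t|>T}F\,dt+o(1)$. Using \eqref{untuned}, and letting $T\to\infty$ and $\eps\to0$, we obtain
\[
I_x(\tau)=r_x\,e^{-\tau Y}h_\tau(p(x))+o(1),\qquad h_\tau(p)=\int F(t,p)\,e^{-\tau F(t,p)}\,dt .
\]
All terms are bounded and $h_\tau\in C_c(\R^d)$. So (c) gives, for every $\tau$,
\[
\Phi_N'(\tau)+\nu\,\Phi_N(\tau)\int h_\tau\,dm\to0 .
\]
The left side is bounded uniformly in $N$ and $\tau$, and $\Phi_N(0)=1$. Solving this linear equation and using
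$\int_0^1h_\tau\,d\tau=\int(1-e^{-F})\,dt$, we get \eqref{laplace}.
\end{proof}

\subsection{Typical energies}

We return to $\Z^d$. The next lemma is where pure point spectrum provides the hypotheses of Proposition
\ref{prop:crit}.

\begin{lemma}\label{lem:typ}
For a.e.\ $E\in I$ there is a random variable $r$, not depending on $\omega_0$, such that $\E r=\nu(E)$ and almost
surely the following hold as $z\to E$ nontangentially.
\begin{itemize}
\item[(i)] $P\rho(S_0(z))\to r$.
\item[(ii)] If $r>0$, then $u_0(z)$ converges in $\ell^2$ to a real vector $u$, and
\[
S_0(z)=\sigma+(z-E)\|u\|^2+o(|z-E|),
\]
where $\sigma$ is a Lebesgue point of $\rho$ and $\rho(\sigma)=r$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $(\omega_x)_{x\ne0}$ such that the spectrum in $I$ is pure point for almost every value of $\omega_0$. By Fubini's
theorem it suffices to prove (i) and (ii) for a.e.\ $E\in I$. Let $r(E)$ be the density of $\bar\mu_0$. Then
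$\E r(E)=\nu(E)$ a.e., and (i) follows from \eqref{avg} and Fatou's theorem on Poisson integrals.

Let $D(E)=\lim_{\eta\downarrow0}\|u_0(E+i\eta)\|^2$ and $\mathcal D=\{D<\infty\}$. By \eqref{ward},
\[
\mu_0(\{E\})=\lim_{\eta\downarrow0}\eta\,|G(0,0;E+i\eta)|\le 1/D(E).
\]
So all atoms of $\mu_0$ lie in $\mathcal D$, and this set does not depend on $\omega_0$. Thus
$\bar\mu_0(I\setminus\mathcal D)=0$, that is, $r=0$ a.e.\ on $I\setminus\mathcal D$.

For $E\in\mathcal D$, the spectral theorem and dominated convergence show that $u_0(z)$ has a real nontangential
limit $u(E)$ in $\ell^2$. Hence $S_0(z)$ has a real limit $\sigma(E)$, and \eqref{diff} gives the stated expansion.
It also gives
\[
\sigma(E)-\sigma(E')=(E-E')\,u(E)\cdot u(E'),\qquad E,E'\in\mathcal D .
\]
If $\|u(E)-u(E')\|\le1$, then $u(E)\cdot u(E')\ge1/2$, since both norms are at least $1$. As $\ell^2$ is separable,
$\mathcal D$ is a countable union of sets on which $\sigma$ has a Lipschitz inverse. So preimages of null sets under
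$\sigma$ are null, and $\sigma(E)$ is a Lebesgue point of $\rho$ for a.e.\ $E\in\mathcal D$. At such $E$, the point
$S_0(E+i\eta)$ tends to $\sigma(E)$ nontangentially, whence $r(E)=\rho(\sigma(E))$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Take $E$ as in Lemma \ref{lem:typ}. We apply Proposition \ref{prop:crit} with $N=L^d$, $p(x)=x/L$, and $m$ the
Lebesgue measure. Let $r_x,\sigma_x,D_x$ be the translates of $r,\sigma,\|u\|^2$; where $r=0$ we put $\sigma=0$ and
$D=1$. Conditions (a) and (b) follow from Lemma \ref{lem:typ} and stationarity. For the third quantity in (b) we also
use that
\[
\sup_x\sum_y|g((x+y)/L)-g(x/L)|\,u(y)^2\to0
\]
by dominated convergence. Condition (c) is the ergodic theorem. Thus $\xi_N$ converges to the desired Poisson process.

It remains to replace $\xi_N$ by $\Xi_{E,L}$. For $R\in\mathbb N$ define a measure on $I$ by
\[
\mathcal N_R(J)=\E\sum_{E_j\in J}|\psi_j(0)|^2\,1_{\{|x_j|>R\}} .
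\]
These measures are dominated by $\E\mu_0$ and decrease to zero. So their densities $\nu_R$ decrease to zero a.e.
Discarding a null set, we may assume that $\nu_R(E)\to0$ and that $E$ is a Lebesgue point of every $\nu_R$.

Let $F$ be continuous and supported in $\{|t|\le T,\ |p|\le T\}$. Put $J_N=[E-T/N,E+T/N]$ and $t_j=N(E_j-E)$.
For large $L$ we have $J_N\subset I$, so
\[
|\xi_N(F)-\Xi_{E,L}(F)|\le\sum_{E_j\in J_N}\sum_y|\psi_j(y)|^2\,|F(t_j,y/L)-F(t_j,x_j/L)| .
\]
The terms with $|y-x_j|\le R$ have total expectation tending to zero, since $F$ is uniformly continuous and
$\E\xi_N$ is bounded on compact sets. In the other nonzero terms, either $|y|\le TL$ or $|x_j|\le TL$. By
stationarity, the expected total weight of the pairs $(j,y)$ with $E_j\in J_N$ and $|y-x_j|>R$ equals
$\mathcal N_R(J_N)$ if $y$ is prescribed, and also if $x_j$ is prescribed. Hence
\[
\limsup_{L\to\infty}\E|\xi_N(F)-\Xi_{E,L}(F)|\le C_F\limsup_{L\to\infty}N\,\mathcal N_R(J_N)=2TC_F\,\nu_R(E).
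\]
Letting $R\to\infty$ completes the proof. \qed

\section{Proof of Theorem \ref{thm2}}

\subsection{Idea of the proof}

To apply Proposition \ref{prop:crit}, we show that at distance $O(1/N)$ from the real axis the Green function of
the graph is concentrated near its source. The local tree structure is not enough for this, because on that scale
the tails go around the cycles of the graph. We use a recursion in the number of vertices. We expand the Green function
along paths of length $R$, remove a path, and pair up the loose half-edges. They land at uniformly random places, so by
\eqref{ward} they hardly affect the Green function beyond the end of the path.

The combination of switchings with \eqref{ward} is borrowed from \cite{BHY}. The path expansion and the double use of
the resolvent identity are standard in the fractional moment method \cite{AM,ASFH}.

\subsection{The tree}

Let $\T_h$ be $\T$ truncated at depth $h$. Write $\Gamma=G^\T(0,0;E+i0)$ and $\Gamma_h=G^{\T_h}(0,0;E)$.
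For $E\in\mathcal L$, fix $s$ as in the definition of $\mathcal L$ and set
\[
\beta_R=\E\,\Psi\big(\diag(E+a_1,\dots,E+a_R)\big),
\]
where the $a_j$ are independent, each being a sum of $K-1$ independent copies of $\Gamma$.

\begin{lemma}\label{lem:tree}
For a.e.\ $E\in\mathcal L$, the variable $\Gamma$ is almost surely real and the following hold.
\begin{itemize}
\item[(i)] $K^R\beta_R\to0$ as $R\to\infty$.
\item[(ii)] Along some sequence $h\to\infty$, we have $\Gamma_h\to\Gamma$ in probability and
\[
\sum_{|y|=h}\E|G^{\T_h}(0,y;E)|^s\to0 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
For a.e.\ $E$, all Green functions used below almost surely have finite nonzero boundary values. The vector
$\psi=G^\T(0,\cdot\,;E+i0)$ is in $\ell^s\subset\ell^2$ and solves $(H-E)\psi=\delta_0$. So
$\overline\Gamma=\bar\psi\cdot(H-E)\psi$ is real.

(i) Let $|y|=R$, and let $y^-$ be the parent of $y$. Remove $y$ and take the Schur complement of $H-E$ onto the path
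from $0$ to $y^-$. Denote its determinant by $\Delta$, so that $\beta_R=\E|\Delta|^{-s}$. Let $\Delta'$ be the minor
obtained by omitting $y^-$. Then $\Delta=\Delta'(\omega_{y^-}-a)$, where $\Delta'$ and $a\in\R$ do not depend on
$\omega_{y^-}$. Moreover,
\[
|G^\T(0,y;E+i0)|^{-1}=|\Delta|\;\big|\omega_y-E-b-(\omega_{y^-}-a)^{-1}\big|,
\]
where $b$ is a sum of $K$ copies of $\Gamma$, and $(\omega_y,b)$ is independent of $(\Delta,\omega_{y^-},a)$.
Put $\kappa=1/(4\|\rho\|_\infty)$. It follows that
\[
\E|G^\T(0,y;E+i0)|^s\ge c\,\E\big(|\Delta|^{-s}1_{\{|\omega_{y^-}-a|\ge\kappa\}}\big),
\]
with $c>0$ independent of $R$. The indicator may be dropped at the cost of a constant, because
\[
\int_{|\lambda-a|\ge\kappa}|\lambda-a|^{-s}\rho(\lambda)\,d\lambda\ge c'\int|\lambda-a|^{-s}\rho(\lambda)\,d\lambda .
\]
Indeed, the two integrals coincide if $a$ is at distance at least $\kappa$ from the compact support of $\rho$.
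Otherwise the first is bounded below and the second is at most $C_s$. Since there are $K^R$ vertices at depth $R$,
(i) follows from the definition of $\mathcal L$.

(ii) Let $\mathcal R$ be the set of energies at which $\Gamma$ is almost surely real. Fix the potential, and regard
$\theta_h=(\Gamma_h-i)/(\Gamma_h+i)$ and $\theta=(\Gamma-i)/(\Gamma+i)$ as functions of the energy. They are boundary
values of analytic functions bounded by $1$, which converge pointwise in the upper half plane. So $\theta_h\to\theta$
weakly-$*$ on $\R$. Almost surely $|\theta_h|=|\theta|=1$ a.e.\ on $\mathcal R$, so there the convergence is strong in
$L^2_{loc}$. Hence
\[
\delta_h(E):=\E\min(1,|\Gamma_h-\Gamma|)
\]
tends to zero in $L^1_{loc}(\mathcal R)$. Along a subsequence we then have
$\delta_h+h^{-1}\sum_{k<h}\delta_k\to0$ a.e.\ on $\mathcal R$. We use this subsequence.

By (i), we can choose $R$ with $2C_sK^{R+1}\beta_R<1$. Let $\gamma$ be the path from $0$ to a leaf $y$ of $\T_h$.
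In the product formula for $W_\gamma$, list first every $(R+1)$-th vertex of $\gamma$ and the at most $R$ vertices
left over at the end. Each of them costs a factor $C_s$. What remains is a product of independent factors, one for
each block of $R$ consecutive vertices. The $s$-th moment of such a factor is given by the formula for $\beta_R$,
with the copies of $\Gamma$ replaced by copies of $\Gamma_k$ for $R$ consecutive values of $k<h$.

Since $\Psi$ is bounded and continuous, this moment is at most $2\beta_R$ if the corresponding $\delta_k$ are small
enough. That is the case for all but $o(h)$ blocks. For the other blocks the moment is at most $C_s^R$. Therefore
\[
K^h\,\E|G^{\T_h}(0,y;E)|^s\le(2C_sK^{R+1}\beta_R)^{h/(R+1)}e^{o(h)}\to0 .\qedhere
\]
\end{proof}

\subsection{The graph}

From now on $E$ is as in Lemma \ref{lem:tree}. We work with the configuration model $\hat X_n$: each of $n$ vertices
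carries $K+1$ half-edges, and these are paired uniformly at random. Let $\hat G$ be the resolvent of the Anderson
Hamiltonian on $\hat X_n$, and let $o$ be a fixed vertex.

\begin{proposition}\label{prop:graph}
There is $M\ge1$ such that, for $n=N$ and $\psi=\hat G(E+iM/N)\delta_o$, the norms $\|\psi\|$ are tight as
$N\to\infty$, and for every $\eps>0$
\[
\lim_{R\to\infty}\limsup_{N\to\infty}\Prob\big(\|1_{\{\dist(o,\cdot)>R\}}\psi\|>\eps\big)=0 .
\]
\end{proposition}

\begin{proof}
Put $\eta=M/N$ and $z=E+i\eta$. Let $n\in[N/2,N]$ have the parity of $N$. Delete from $\hat X_n$ the edge through the
first half-edge of $o$, and denote its other endpoint by $o^*$. Call the resulting graph $X_n$, and let $G$ be its
resolvent at $z$. Set
\[
\chi_n=\E\|G\delta_o\|^s .
\]

{\bf Step 1: expansion along paths.}
Let $R$ be odd, and let $h$ be chosen in Step 2. Constants $C$ may depend on $R$ and $h$, but not on $M$ or $N$.
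Let $\mathcal T$ be the event that the ball of radius $R+h+3$ around $o$ in $X_n$ is a copy of $\T_{R+h+3}$ which does
not contain $o^*$. Its complement has probability at most $C/N$. By \eqref{crude}, the complement contributes at most
$C$ to $\chi_n$.

On $\mathcal T$ we iterate the identity $G\delta_x=G(x,x)(\delta_x-G^{(x)}A\delta_x)$ and get
\begin{equation}\label{expand}
G\delta_o=\sum_{|y|\le R}\pm W_{\gamma(y)}\,\delta_y
+\sum_{|y|=R}\ \sum_{c\text{ child of }y}\pm W_{\gamma(y)}\,G^{(\gamma(y))}\delta_c ,
\end{equation}
where $\gamma(y)$ is the path from $o$ to $y$. By \eqref{W}, the first sum contributes at most $C$ to $\chi_n$.

Fix one of the $K^{R+1}$ terms of the second sum, specified by the labels of the half-edges used. Write
$\gamma=(\gamma_0,\dots,\gamma_R)$ for its path, so that $\gamma_R=y$. The path has $(K-1)(R+1)$ neighbors other than
$c$, which we call side vertices. For a side vertex $b$, let $T_b$ be the tree of depth $h$ formed by $b$ and its
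descendants. Let $U$ be the union of the trees $T_b$ and the children of their leaves.

{\bf Step 2: the weight of a path.}
We claim that $h$ can be chosen so that, for all large $N$, on $\mathcal T$
\begin{equation}\label{weight}
\E\big(|W_\gamma|^s\ \big|\ X_n,\ \omega_v,\ v\notin\gamma\cup U\big)\le2C_s\beta_R .
\end{equation}
Listing $y$ first, we have $W_\gamma=G(y,y)/\det(J_R-Q)$. Here $J_R$ carries the potential of
$\gamma_0,\dots,\gamma_{R-1}$, and
\[
Q_{jk}=z\,\delta_{jk}+\sum_{b\sim\gamma_j}\sum_{b'\sim\gamma_k}G^{(\gamma)}(b,b'),\qquad0\le j,k<R ,
\]
with $b,b'$ running over side vertices. Averaging over the potential on $\gamma$ thus gives at most $C_s\Psi(Q)$.

Cut the edges from the leaves of the trees $T_b$ to their children, and apply the resolvent identity twice. This gives
\[
G^{(\gamma)}(b,b')-\delta_{bb'}G^{T_b}(b,b)=\sum G^{T_b}(b,\ell)\,G^{(\gamma)}(a,a')\,G^{T_{b'}}(\ell',b'),
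\]
where the sum is over the leaves $\ell$ of $T_b$ and $\ell'$ of $T_{b'}$, and over their children $a$ and $a'$.
The outer factors do not depend on $\omega_a$ or $\omega_{a'}$. We average over the potential at the children of the
leaves. By \eqref{fm}, the $s$-th moment of the right side is at most $C_sK^2Z_bZ_{b'}$, where
$Z_b=\sum_\ell|G^{T_b}(b,\ell)|^s$.

Now let $N\to\infty$, so that $z\to E$, and then let $h\to\infty$ along the sequence of Lemma \ref{lem:tree}(ii).
Then $Z_b\to0$ in probability. So $Q$ converges in law to the diagonal matrix in the definition of $\beta_R$,
uniformly in the conditioning. Since $\Psi$ is bounded and continuous, \eqref{weight} follows.

{\bf Step 3: switching.}
Delete $\gamma$, and join the freed half-edges of the side vertices in pairs, in a fixed order. Their number is even,
since $R$ is odd. Call the new graph $X'$, and put $n'=n-R-1$.

This construction makes sense on the event $\mathcal T_0\supset\mathcal T$ that $\gamma$ is a simple path avoiding
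$o^*$ and that its remaining half-edges are paired outside $\gamma$. Given $\gamma$, the pairings in $\mathcal T_0$
correspond bijectively to the following data: a pairing on the other $n'$ vertices, together with a list of distinct
oriented edges of it. The list consists of $(c,o^*)$, which is the deleted edge, and the new edges. Consequently, given
$\mathcal T_0$, the rooted graph $(X',c)$ has the law of $(X_{n'},o)$, and given $X'$ the new edges form a uniformly
random list of distinct edges.

Let $\omega'$ be the potential on $X'$ which equals $\omega$ outside $U$ and is an independent copy of $\omega$ on $U$.
(Outside $\mathcal T$ we take $U$ empty.) It is i.i.d.\ and independent of $X_n$. Let $H'$ be the corresponding
Hamiltonian on $X'$, and put $\phi=(H'-z)^{-1}\delta_c$.

Every vertex of $U$ is within distance $h+1$ of a new edge. Given $(X',c,\omega')$, any given vertex has this property
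with probability at most $C/N$. By Jensen's inequality,
\begin{equation}\label{phi}
\E\big(1_{\mathcal T}\|\phi\|^s\big)\le\chi_{n'},\qquad
\E\big(1_{\mathcal T}\|1_U\phi\|^s\big)\le CN^{-s/2}\chi_{n'} .
\end{equation}
The operator $H^{(\gamma)}-H'$ acts within $U$ and has bounded norm. So
\begin{equation}\label{split}
\|G^{(\gamma)}\delta_c\|\le\|\phi\|+C\|1_U\phi\|\sum_{a\in U}\|G^{(\gamma)}\delta_a\| .
\end{equation}

{\bf Step 4: bound on the norm.}
Given $X_n$ and $\omega'$, the vector $\phi$ is fixed, while the variables $\omega_v$, $v\in\gamma\cup U$, are still
independent with density $\rho$. For the first term of \eqref{split} we use \eqref{weight}. For the second we
use \eqref{W}, and then \eqref{crude} at the site $a$. With \eqref{phi}, this yields
\[
\E\big(1_{\mathcal T}|W_\gamma|^s\|G^{(\gamma)}\delta_c\|^s\big)
\le\big(2C_s\beta_R+C(N\eta)^{-s/2}\big)\chi_{n'} .
\]
Summing in \eqref{expand}, we get
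\[
\chi_n\le C+\big(2C_sK^{R+1}\beta_R+CM^{-s/2}\big)\chi_{n-R-1}.
\]
By Lemma \ref{lem:tree}(i), we can choose $R$, then $h$, and then $M$ so that the bracket is at most $1/2$.
This fixes $M$. Since $\chi_n\le C_sN^{s/2}$ by \eqref{crude}, iteration shows that for large $N$
\begin{equation}\label{chi}
\chi_n\le C_*\qquad\text{for }3N/4\le n\le N,
\end{equation}
with $C_*$ independent of $N$.

From now on $n=N$. Restoring the deleted edge gives
\begin{equation}\label{restore}
\hat G\delta_o=\big(1-\hat G(o^*,o)\big)\,G\delta_o-\hat G(o,o)\,G\delta_{o^*} .
\end{equation}
The coefficients are tight by \eqref{fm}, and $(X_N,o^*)$ has the same law as $(X_N,o)$. So $\|\hat G\delta_o\|$ is
tight. The vertices are exchangeable and the degree is bounded, so the maximum of $\|\hat G\delta_v\|$ over any ball
of fixed radius around $o$ is tight as well.

{\bf Step 5: the tails.}
Keep $M$, and apply Steps 1--3 with an arbitrary odd $R$. By \eqref{expand} and \eqref{split}, on $\mathcal T$ the norm
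of $G\delta_o$ outside the ball of radius $R$ is at most
\[
\sum_{y,c}|W_\gamma|\,\|\phi\|+C\sum_{y,c}|W_\gamma|\,\|1_U\phi\|\sum_{a\in U}\|G^{(\gamma)}\delta_a\| .
\]
By \eqref{weight}, \eqref{phi} and \eqref{chi}, the first sum has $s$-th moment at most $2C_sC_*K^{R+1}\beta_R$.

The second sum tends to zero in probability as $N\to\infty$. Indeed, $W_\gamma$ is tight, and $\|1_U\phi\|\to0$ in
probability by \eqref{phi} and \eqref{chi}. Also, the vector
\[
G^{(\gamma)}\delta_a=\hat G\delta_a+\sum_{v\in\gamma}\ \sum_{b\notin\gamma,\ b\sim v}G^{(\gamma)}(b,a)\,\hat G\delta_v
\]
(with adjacency in $\hat X_N$) has tight norm, by \eqref{fm} and Step 4.

Since $K^R\beta_R\to0$, the tail bound holds for $G\delta_o$, and by symmetry for $G\delta_{o^*}$. It passes to
$\hat G\delta_o$ by \eqref{restore}.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

The multigraph $\hat X_N$ is simple with probability bounded away from zero, and conditioned on this event it is
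uniform \cite{Bo}. So Proposition \ref{prop:graph} holds for the graph of Theorem \ref{thm2}, with any vertex $x$ in
place of $o$. Let $G$ now be the resolvent of $H_N$. We apply Proposition \ref{prop:crit} with $p\equiv0$, so that
$\xi_N$ is the rescaled eigenvalue process. We take
\[
D_x=\|u_x(z_i)\|^2,\qquad\sigma_x=\re S_x(z_i),\qquad r_x=\rho(\sigma_x).
\]

Let $\psi=G(z_{iM})\delta_x$, and let $w$ be nonreal. The resolvent identity gives, for every $R$,
\[
\|G(z_w)\delta_x-\psi\|\le C_w\|1_{\{\dist(x,\cdot)>R\}}\psi\|
+\frac{C_w}N\sum_{\dist(x,y)\le R}|\psi(y)|\,\|G(z_w)\delta_y\| .
\]
For fixed $R$, the last term tends to zero in probability by \eqref{crude}. By Proposition \ref{prop:graph}, the left
side therefore tends to zero in probability.

The variables $1/G(x,x;z_w)=\omega_x-S_x(z_w)$ are tight by \eqref{fm}. So $D_x$ is tight, and
$\|u_x(z_w)-u_x(z_i)\|=o(1)$ for every nonreal $w$. The case $w=-i$ shows that $u_x(z_i)$ is asymptotically real.
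Hence $u_x(z_w)\cdot u_x(z_{w'})=D_x+o(1)$ for all nonreal $w,w'$. By \eqref{diff} and \eqref{ward}, this gives the first
three parts of (b). In particular, $S_x(z_w)-\sigma_x=o(1)$.

Next we find the empirical distribution of the $\sigma_x$. For fixed $\eta>0$ and $N>1/\eta$, \eqref{diff} and the
monotonicity of $\|u_x\|$ give
\[
|S_x(z_i)-S_x(E+i\eta)|\le\eta D_x .
\]
Approximating the resolvent by polynomials, we see that $S_x(E+i\eta)$ is a uniform limit of functions of a bounded
neighborhood of $x$ and the potential there. With probability tending to one, all but $o(N)$ of these neighborhoods
are trees, and disjoint neighborhoods carry independent potentials. So the empirical distribution of $S_x(E+i\eta)$
converges in probability to the law of $S_0(E+i\eta)$ on the $(K+1)$-regular tree. Letting $\eta\to0$, we conclude that
the empirical distribution of the $\sigma_x$ converges in probability to the law of
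\[
\sigma=E+\Gamma^{(1)}+\dots+\Gamma^{(K+1)},
\]
where the $\Gamma^{(j)}$ are independent copies of $\Gamma$.

By Lemma \ref{lem:tree}, $\sigma$ is real. Its law is absolutely continuous, because $1/\Gamma$ is the sum of
$\omega_0$ and an independent variable. So $\rho$ is almost surely continuous at $\sigma$. This proves (a), the last part
of (b), and (c) with $\nu=\E\rho(\sigma)$. By \eqref{avg} on the regular tree, $\E\rho(\sigma)=\nu_K(E)$ for a.e.\
such $E$. Proposition \ref{prop:crit} now gives Theorem \ref{thm2}. \qed

\begin{thebibliography}{99}

\bibitem{AM} M. Aizenman, S. Molchanov, Localization at large disorder and at extreme energies: an elementary
derivation, Comm. Math. Phys. 157 (1993).

\bibitem{ASFH} M. Aizenman, J. Schenker, R. Friedrich, D. Hundertmark, Finite-volume fractional-moment criteria for
Anderson localization, Comm. Math. Phys. 224 (2001).

\bibitem{AW06} M. Aizenman, S. Warzel, The canopy graph and level statistics for random operators on trees,
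Math. Phys. Anal. Geom. 9 (2006).

\bibitem{AW13} M. Aizenman, S. Warzel, Resonant delocalization for random Schr\"odinger operators on tree graphs,
J. Eur. Math. Soc. 15 (2013).

\bibitem{AW15} M. Aizenman, S. Warzel, Random Operators, Graduate Studies in Mathematics 168, AMS, 2015.

\bibitem{BHY} R. Bauerschmidt, J. Huang, H.-T. Yau, Local Kesten--McKay law for random regular graphs,
Comm. Math. Phys. 369 (2019).

\bibitem{Bo} B. Bollob\'as, A probabilistic proof of an asymptotic formula for the number of labelled regular graphs,
European J. Combin. 1 (1980).

\bibitem{DE} A. Dietlein, A. Elgart, Level spacing and Poisson statistics for continuum random Schr\"odinger
operators, J. Eur. Math. Soc. 23 (2021).

\bibitem{DN} D. Dolgopyat, P. N\'andori, The first encounter of two billiard particles of small radius,
arXiv preprint (2016).

\bibitem{FZ} J. Fan, G. Zou, Poisson statistics of one-dimensional random band matrices, arXiv:2609.23389.

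\bibitem{Ge} L. Geisinger, Poisson eigenvalue statistics for random Schr\"odinger operators on regular graphs,
Ann. Henri Poincar\'e 16 (2015).

\bibitem{GK} F. Germinet, F. Klopp, Spectral statistics for random Schr\"odinger operators in the localized regime,
J. Eur. Math. Soc. 16 (2014).

\bibitem{Ha} Y. Han, Poisson statistics for one-dimensional Anderson--Bernoulli Schr\"odinger operators,
arXiv:2610.21268.

\bibitem{KN} R. Killip, F. Nakano, Eigenfunction statistics in the localized Anderson model,
Ann. Henri Poincar\'e 8 (2007).

\bibitem{LL} S. Liu, P. Lopatto, Mobility edge for the Anderson model on random regular graphs, preprint (2026).

\bibitem{Me} J. Mecke, Station\"are zuf\"allige Ma{\ss}e auf lokalkompakten Abelschen Gruppen,
Z. Wahrsch. Verw. Gebiete 9 (1967).

\bibitem{Mi} N. Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model,
Comm. Math. Phys. 177 (1996).

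\bibitem{Mo} S. Molchanov, The local structure of the spectrum of the one-dimensional Schr\"odinger operator,
Comm. Math. Phys. 78 (1981).

\bibitem{O} OpenAI, Pure-point spectrum for the two-dimensional Anderson model at every positive disorder,
preprint, github.com/openai/math (September 2026).

\bibitem{Si} B. Simon, Cyclic vectors in the Anderson model, Rev. Math. Phys. 6 (1994).

\bibitem{SW} B. Simon, T. Wolff, Singular continuous spectrum under rank one perturbations and localization for random
Hamiltonians, Comm. Pure Appl. Math. 39 (1986).

\end{thebibliography}

\end{document}
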